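\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\uG}{\underline{G}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
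\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ch}{Ch}

\title[On the length of locally analytic vectors]{On the length of the locally analytic vectors in $p$-adic Banach representations of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the locally analytic vectors in an admissible Banach representation of a $p$-adic reductive group have finite length as soon as they have an infinitesimal character. There is no condition on the group, the prime or the character. This gives the finite length assertion in a conjecture of Dospinescu--Schraen for all such representations.
\end{abstract}
\maketitle

\section{Introduction}

Let $\uG$ be a connected reductive group over $\Q_p$, with Lie algebra $\g$, and let $G=\uG(\Q_p)$. Groups over finite extensions $F/\Q_p$ are included by restriction of scalars. Let $\Pi$ be an admissible Banach representation of $G$, not necessarily unitary, over a finite extension $E/\Q_p$. By Schneider--Teitelbaum \cite{ST}, its locally $\Q_p$-analytic vectors form a dense subspace $\Pi^{\an}$, which is an admissible locally analytic representation. Usually $\Pi^{\an}$ has more constituents than $\Pi$. Dospinescu--Schraen \cite[Conjecture 1.2]{DS} conjectured that if $\Pi$ is absolutely irreducible, then $\Pi^{\an}$ has finite length and only scalar endomorphisms, hence an infinitesimal character. We show that an infinitesimal character always forces finite length, as in Harish-Chandra's theorem for real groups.

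\begin{thm}\label{thm:main}
If $\Pi^{\an}$ is killed by an ideal of finite codimension in the center $Z(\g)$ of $U(\g)$, then $\Pi^{\an}$ is topologically of finite length as a representation of $G$.
\end{thm}

For $\GL_2(F)$ and the units of a quaternion algebra over $F$, this is a recent theorem of Ding \cite{Ding}. For unitary representations of $\GL_2(\Q_p)$ the constituents had been studied through the $p$-adic Langlands correspondence (see \cite{Col19}), and for principal series they were described by Orlik--Strauch \cite{OS}. For general groups, Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS2} showed that the Gelfand--Kirillov dimension of $\Pi$ is less than twice the dimension of the flag variety. Sorgdrager \cite{Sor} obtained the sharp bound for $\GL_2(F)$ and quaternion units when $p>2$.

Theorem~\ref{thm:main} implies that $\Pi$ and its space of locally algebraic vectors have finite length. It applies to all Hecke eigenspaces in completed cohomology that are known to have an infinitesimal character, such as those treated in \cite{DPS1} and \cite{PQ}. We say nothing about the other assertion of the conjecture, on endomorphisms. Note also that $G$ cannot be replaced by a compact open subgroup: the locally constant functions on $\mathbb P^1(\Q_p)$ have infinite length under $\GL_2(\Z_p)$.

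Here is an outline of the proof. The dual of $\Pi^{\an}$ is an inverse limit of modules over completed enveloping algebras, indexed by a level $n$. We show that these modules have finite length (Proposition~\ref{prop:level}), and that one level detects every subquotient of $\Pi^{\an}$ (Proposition~\ref{prop:depth}). The second statement is the main point. It is an analogue of boundedness of depth for smooth representations.

As $n\to\infty$ the operators $\exp(p^nY)$, $Y\in\g$, commute more and more closely. So a sequence of modules of growing level has a limiting support in the space of continuous characters of $\g$. Such a character is the same as a section $x$ of $\g\otimes\cO(1)$ on the Fargues--Fontaine curve. We prove the following.
\begin{itemize}
\item Only nilpotent $x$ occur. Here we use the Banach space, and not just $\Pi^{\an}$.
\item After Beilinson--Bernstein localization, the nilpotent locus has the smallest dimension allowed by Bernstein's inequality.
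\item Consequently, the top-dimensional part of a limiting support can be continued along the flow that modifies the trivial bundle by $\exp(hx/t)$.
\item For large generic $h$, this flow moves $x$ close to $0$ modulo $G$.
\end{itemize}
If there were subquotients of unbounded depth, their limiting support would be non-empty, $G$-stable and bounded away from $x=0$. This contradicts the last two points.

The first point extends an idea of Sorgdrager \cite{Sor}, who compares the symbols of Casimir operators at different radii. Localization and Bernstein's inequality in this setting are due to Ardakov--Wadsley \cite{AW}. Our dimension count is modeled on those for the global nilpotent cone of an algebraic curve \cite{Gin}, \cite{CL}, and the flow is modeled on the quadratic Hitchin flow \cite{Hit}.

\subsection{Notation}
We write $\cO_E$ for the integers of $E$ and $\varpi$ for a uniformizer, and we normalize $|p|=p^{-1}$. We may enlarge $E$ at will, and we assume that it splits $\uG$. Let $\Fl$ be the flag variety and $\delta=\dim\Fl$. We identify $\g$ with $\g^*$ by an invariant form.

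The letter $C$ denotes a complete algebraically closed extension of $\Cp$. The subfield \emph{generated} by a subset of $C$ is the smallest such extension containing it. We use the theory of the curve $X_C$ from \cite{FF}, with its rings $B$, $B_e$, $\BdR$, its point $\infty$, the map $\theta\colon\BdR\to C$ and the period $t$. Thus $H^0(X_C,\cO(a))=B^{\varphi=p^a}$. This is a Banach space for the Gauss norm $\|\sum p^i[a_i]\|=\sup p^{-i}|a_i|$. For a vector bundle $T$ on $X_C$, let $T^+$ be its part of positive slopes.

Put $\mathbb X(C)=\g^*\otimes B^{\varphi=p}$. This is also the set of continuous characters $\g\to1+\mathfrak m_C$. Writing $e^Y(x)$ for the value of the character $x$ at $Y$, we have $\langle x,Y\rangle=\log[(e^{Y/p^k}(x))_k]$. The space $\mathbb X$ is a perfectoid open polydisc, and the sets $\|x\|\le\epsilon$ form a basis of neighborhoods of $0$. We regard $Y\in\g$ as the function $\langle\theta x,Y\rangle$ on $\mathbb X$. We call $x$ \emph{nilpotent} if $P(x)=0$ in $B$ for all homogeneous invariant polynomials $P$ of positive degree.

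\section{Preliminaries}

From now on $\Pi$ is as in Theorem~\ref{thm:main}. Let $M$ and $M^{\an}$ be the duals of $\Pi$ and $\Pi^{\an}$.

\subsection{Localization}
Let $\cL\subset\g_E$ be an $\cO_E$-lattice and $L=\cL\cap\g$. For $n\gg0$ let $U_{\cL,n}$ be the $p$-adic completion of $U(p^n\cL)$, and let $H_n=\exp(p^{n+2}L)$. For a coadmissible module $N$ over the distribution algebra of $G$, put
\[
N_{\cL,n}=U_{\cL,n}[1/p]\otimes_{D(H_n,E)}N .
\]
This module is finitely generated and carries an action of the stabilizer of $\cL$ in $G$. The functor $N\mapsto N_{\cL,n}$ is exact, and if $N\ne0$, then $N_{\cL,n}\neq0$ for all large $n$. Indeed, the crossed products of $U_{\cL,n}[1/p]$ with a small compact open subgroup $H$ give a Fr\'echet--Stein presentation of $D(H,E)$ \cite[\S6]{Ard}.

Fix a lattice $\cL_0$ that is the sum of a Chevalley lattice and a lattice in the center. Suppose that $N$ has an infinitesimal character, and represent it by a dominant weight. For $n$ large in terms of this weight, let $\widehat{\mathcal D}$ be the corresponding completed sheaf of twisted differential operators of level $n$ on the formal flag scheme, with $p$ inverted \cite[\S6]{AW}. Put $\Loc_n(N)=\widehat{\mathcal D}\otimes N_{\cL_0,n}$. Let $\Ch_n(N)$ be the support of the reduction modulo $\varpi$ of a coherent lattice in $\Loc_n(N)$. It is a closed subset of the special fiber of $T^*\Fl$.

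\begin{lem}\label{lem:loc}
If $N_{\cL_0,n}\ne0$, then $\dim\Ch_n(N)\ge\delta$. If $\dim\Ch_n(N)\le\delta$, then $N_{\cL_0,n}$ has finite length.
\end{lem}
\begin{proof}
By \cite[\S6]{AW}, the functor $\Gamma$ is exact on coherent $\widehat{\mathcal D}$-modules, and $\Gamma(\widehat{\mathcal D})$ is the central quotient of $U_{\cL_0,n}[1/p]$. The second fact is stated there for very good $p$, but it holds in general (cf.\ \cite[\S5.3]{Ard}). Namely, before completion the augmented \v Cech complex has finitely generated cohomology over $U(p^n\cL_0)$, because the moment map is proper. This cohomology is $p$-power torsion by the classical theorem of Beilinson--Bernstein. So it has bounded exponent, and the completed complex is exact after inverting $p$.

It follows that a submodule of $N_{\cL_0,n}$ is the module of global sections of the subsheaf it generates. By Bernstein's inequality \cite[\S7]{AW}, the reduction of a non-zero coherent $\widehat{\mathcal D}$-module has support of dimension at least $\delta$. Both claims follow, since multiplicities along $\delta$-dimensional components are additive.
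\end{proof}

\subsection{A nilpotence criterion}\label{sec:nilp}
In this subsection we work over $\Q_p$. Fix a uniform open subgroup $H\subset G$ with ordered basis $(h_i)$, and put $b_i=h_i-1$. For $\rho\in p^{\Q}$ less than and close to $1$, the norm $\|\sum c_\alpha b^\alpha\|_\rho=\sup|c_\alpha|\rho^{|\alpha|}$ on $\Z_p[[H]]$ is multiplicative, and its graded ring is a polynomial ring over $\gr\Z_p$ \cite[\S4]{ST}. Choose a lattice $M^\circ=Q/K$ in $M$, with $Q$ finite free over $\Z_p[[H]]$, and give it the quotient seminorms.

\begin{lem}\label{lem:basis}
There are a topological $\Z_p$-basis $(m_\alpha)$ of $M^\circ$, integers $|\alpha|\ge0$ and $\rho_*<1$ such that $\|\sum c_\alpha m_\alpha\|_\rho=\sup|c_\alpha|\rho^{|\alpha|}$ for all $\rho\ge\rho_*$.
\end{lem}
\begin{proof}
We have $K/p\subset Q/p$. Choose finitely many $k_j\in K$ whose symbols generate $\gr(K/p)$, for the filtration induced by the powers of the maximal ideal on $Q/p$. For $\rho$ close to $1$ these are also their symbols for $\|\cdot\|_\rho$. Choose some of the $b^\beta k_j$ whose symbols form a basis of $\gr(K/p)$, and monomials $m_\alpha\in Q$, of degree $|\alpha|$, that complete it to a basis of $\gr(Q/p)$. The first family is a topological basis of $K$. The two together form a topological basis of $Q$. It is orthogonal for $\|\cdot\|_\rho$, because its symbols are independent over $\gr\Z_p$.
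\end{proof}

Let $\Z_p[\g]$ be the group ring of the discrete group $\g$, with basis $(e^Y)$. For $\phi=\sum c_Ye^Y\in\Q_p[\g]$ and $n\gg0$ put $\phi_n=\sum c_Y\exp(p^nY)$. Let $\rho_n=p^{-1/p^n}$, and define $\|\phi\|_\Pi$ to be the $\limsup$ of the operator norms of $\phi_n$ on $(M,\|\cdot\|_{\rho_n})$.

\begin{prop}\label{prop:nilp}
If $x\in\mathbb X(C)$ satisfies $|\phi(x)|\le\|\phi\|_\Pi$ for all $\phi\in\Z_p[\g]$, then $x$ is nilpotent.
\end{prop}
\begin{proof}
For $\phi\in\Z_p[\g]$ write $\phi_nm_\beta=\sum a_{\alpha\beta}m_\alpha$, and call $(|\alpha|-|\beta|)/p^n$ the \emph{weight} of the entry $a_{\alpha\beta}$. As $\phi_n$ has $\rho_*$-norm at most $1$, an entry of valuation $i$ has weight at least $-ci/p^n$, with $c$ constant. Let $\nu_j(\phi)\in[0,\infty]$ be the $\liminf_n$ of the infimum of the weights of the entries not divisible by $p^j$. The bound just given makes the entries of large valuation uniformly negligible, so
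\begin{equation}\label{eq:nu}
\|\phi\|_\Pi=\sup_{j\ge1}p^{\,1-j-\nu_j(\phi)}.
\end{equation}
Each $\nu_j$ is ultrametric and depends only on $\phi$ modulo $p^j$. We have $\nu_{j+1}\le\nu_j$ and $\nu_{j+1}(p\phi)=\nu_j(\phi)$. By the Campbell--Hausdorff formula $\|(\phi\psi)_n-\phi_n\psi_n\|_{\rho_n}\to0$, so $\nu_j(\phi\psi)\ge\nu_j(\phi)+\nu_j(\psi)$. The ring $\F_p[\g]$ is perfect, and its Frobenius $e^Y\mapsto e^{pY}$ replaces $n$ by $n+1$. Hence $\nu_1(\lambda^p)=p\nu_1(\lambda)$.

We have $(\Z/p^j)[\g]=W_j(\F_p[\g])$, and we claim that $\nu_j([\lambda])=\nu_1(\lambda)$. For $k\ge j$ write $[\lambda]=\psi^{p^k}$, where $\psi$ lifts $\lambda^{1/p^k}$. Split the matrix of $\psi_n$ as $A+pA'$, where $A$ consists of the unit entries. A word in $(A+pA')^{p^k}$ that is non-zero modulo $p^j$ has at least $p^k-j$ factors $A$. So $\nu_j([\lambda])\ge(1-j/p^k)\nu_1(\lambda)$, and the claim follows as $k\to\infty$.

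Write $\phi=\sum p^i[\lambda_i]$. Then $\nu_j(\phi)=\min_{i<j}\nu_1(\lambda_i)$: the inequality $\ge$ is clear, and for $\le$ we evaluate $\nu_{i+1}(\phi)$ at the first $i$ attaining the minimum. By \eqref{eq:nu},
\[
\|\phi\|_\Pi=\sup_i p^{-i-\nu_1(\lambda_i)}.
\]
The point $x$ gives a homomorphism $x^\flat\colon\F_p[\g]\to\cO_{C^\flat}$. Applying the hypothesis to approximations of $[\lambda]$, we get $|x^\flat(\lambda)|\le p^{-\nu_1(\lambda)}$. Therefore $\|W(x^\flat)(\phi)\|\le\|\phi\|_\Pi$ for all $\phi\in\Q_p[\g]$, where the left side is the Gauss norm on $B$.

Let $P$ be a homogeneous invariant polynomial of positive degree, written in a basis $(Y_i)$ of $\g$. After replacing $P$ by a power, it is the symbol of an element of $Z(\g)$ that kills $M^{\an}$. The $p^nY_i$ have bounded $\rho_n$-norm. Hence $P(p^nY_i)$, with the factors in any order, acts on the $\rho_n$-completion of $M$ with norm $O(p^{-n})$. Put $\phi^{(a)}=P\bigl(p^{-a}(e^{p^aY_i}-1)\bigr)$. Then $\|\phi^{(a)}\|_\Pi\to0$ as $a\to\infty$, while $W(x^\flat)(\phi^{(a)})\to P(x)$ in $B$. So $P(x)=0$.
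\end{proof}

\subsection{A rigidity lemma}
Let $C_0\subset C$, let $\cE=\bigoplus_i\cO(a_i)$, and let $z=(z_i)\in H^0(X_C,\cE)$. Suppose that $z$ satisfies a finite system of polynomial equations over $C_0$. Each equation is either homogeneous with coefficients in $\bigoplus_aH^0(X_{C_0},\cO(a))$, or an equation in some $\BdR/t^m$ with coefficients coming from $C_0$. The Jacobian at $z$ is a map $J\colon\cE\to\cF$ of coherent sheaves. We call $T=\ker J$ the \emph{tangent bundle} of the system.

\begin{lem}\label{lem:rigid}
If $T^+=0$, then every $z_i$ with $a_i=1$ is defined over $C_0$.
\end{lem}
\begin{proof}
The norm on $C\widehat\otimes_{C_0}C$ is multiplicative \cite[\S3]{Poi}, so its Berkovich spectrum $\Delta$ is connected \cite[\S7.4]{Ber}. Embed all its completed residue fields in one field $C'$, compatibly with the first factor. For $\xi\in\Delta$, the second factor then gives another solution $z_\xi$ over $C'$. The function $\xi\mapsto\|z_\xi-z\|$ is continuous, as one sees by approximating $z$ by Witt vectors. It vanishes at the diagonal point.

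The map $H^0(X_{C'},J)$ comes from a morphism of Banach--Colmez spaces, so it has closed image \cite{Col02}, \cite{LB}. Since $J(z_\xi-z)=O(\|z_\xi-z\|^2)$, the distance from $z_\xi-z$ to $H^0(X_{C'},T)$ is $O(\|z_\xi-z\|^2)$ as well. Hence every small value of our function is the norm of an element of $H^0(X_{C'},T)$. This space is finite-dimensional over $\Q_p$, so there are only countably many such values. By connectedness $z_\xi=z$ for all $\xi$. If $z_i=\log[y^\flat]$ with $y\in 1+\mathfrak m_C$, we get $y\otimes1=1\otimes y$, that is, $y\in C_0$.
\end{proof}

\section{The nilpotent cone}

Fix an irreducible algebraic representation $V$ of $\uG_E$ with regular highest weight. Let $V^+\subset V$ be the cone of highest weight vectors. A non-zero $v\in V^+$ determines a Borel subalgebra $\fb_v$ with nilradical $\fn_v$. Define a closed $G$-stable subspace $S\subset\mathbb A^1\times V\times\mathbb X$ over $\Cp$ by
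\[
S(C)=\{(h,v,x)\mid x\text{ is nilpotent},\ v\in V^+(C),\ (\theta x)v=0\}.
\]
For $v\neq0$ the last condition says that $\theta x\in\fn_v$. The coordinate $h$ is unconstrained, and $G$ fixes it. Let $|S|$ be the locally compact space of rank one points, and $\cH(w)$ the completed residue field of $w\in|S|$. Put $d=\delta+2$.

\subsection{Dimension}
\begin{prop}\label{prop:dim}
For $(h,v,x)\in S(C)$, the pair $(v,x)$ is defined over a subfield generated by $d-1$ elements. In particular, for $w\in|S|$, the residual transcendence degree and the rational rank of $\cH(w)/\Cp$ add up to at most $d$.
\end{prop}
\begin{proof}
The second claim follows from the first by Abhyankar's inequality. For the first, take a Borel subalgebra $\fb$ whose nilradical $\fn$ contains $\theta x$. It suffices to define $(x,\fb)$ using $\delta$ generators.

Let $\mathcal P$ be the projective $\Q_p$-scheme of those filtrations $F^\bullet$ of $\g$ that are geometrically Jacobson--Morozov filtrations. Geometrically it is a finite disjoint union of partial flag varieties. Let $\mathcal Z=\{(F,e)\mid e\in F^2\}$. The filtration of $x$ at the generic point of $X_C$ extends to a map $X_C\to\mathcal P$. This gives subbundles $\cF^i\subset\g\otimes\cO$ with $x\in H^0(\cF^2(1))$. Represent this map by homogeneous coordinates $\omega$ in some $H^0(\cO(a))$, without common zero. Write affine coordinates of $\fb$ as $\theta z$, with $z\in H^0(\cO(1))^\delta$.

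Let $F$ be the fiber of $\cF$ at $\infty$. Let $\mathcal Y\subset\mathcal Z\times\Fl$ consist of the triples $(F',e,\fb')$ such that $(F',\fb')$ is conjugate to $(F,\fb)$ and $e\in F'^2\cap\fn'$. It is smooth and defined over $\overline\Q_p$. We impose on $(\omega,x,z)$ the bihomogeneous equations of $\mathcal Z$, and at $\infty$ those of the closure of $\mathcal Y$. Let $T$ be the tangent bundle.

At the generic point of $X_C$ we are in the open orbit of a component of $\mathcal Z$, where $\mathcal Z\to\g$ is an immersion. So $T$ is generically generated by global sections, namely those given by the action of $\g$, by scaling $\omega$, and by adding $t$ to an entry of $z$. Hence its slopes are non-negative and $\deg T^+=\deg T$.

We now bound this degree. Choose a grading $\g_C=\bigoplus\g_i$ that splits $F$ and comes from a maximal torus in the Borel subgroup of $\fb$. Put $r_1=\dim\g_1$ and $u_i=\dim(\g_{-i}\cap\fn)$. Then $\delta=u_0+r_1+\rk\cF^2$, and at our point
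\[
\dim\mathcal Y-\dim\mathcal Z=\dim F^0/(F^0\cap\fb)-\dim F^2/(F^2\cap\fn)=u_0+u_1 .
\]
The bundles $\gr^i\cF$ and $\gr^{-i}\cF$ are dual, so
\[
\deg T=-\deg\cF^0+\deg\cF^2(1)+u_0+u_1=\rk\cF^2-\deg\gr^1\cF+u_0+u_1 .
\]
The map $\ad x\colon\gr^{-1}\cF\to(\gr^1\cF)(1)$ is injective, with cokernel of length $2\deg\gr^1\cF+r_1$. At $\infty$ it sends $\g_{-1}\cap\fn$, of dimension $u_1$, into $\g_1\cap\fn$, of dimension $r_1-u_1$. So this length is at least $2u_1-r_1$. Thus $-\deg\gr^1\cF\le r_1-u_1$, and $\deg T\le\delta$.

If $T^+\ne0$, then the differential of some coordinate of $x$ or $z$ is non-zero on $T^+$, because their common kernel lies in $\cO\omega$. Add the equation fixing the value of that coordinate. This adds one generator to the field of definition. It replaces $T^+$ by a proper subsheaf, which has smaller degree since non-zero quotients of $T^+$ have positive degree. After at most $\delta$ steps $T^+=0$, and Lemma~\ref{lem:rigid} applies.
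\end{proof}

\subsection{Modifications}
Let $(h,v,x)\in S(C)$ and lift $h$ to $\tilde h\in\BdR$. Modifying the trivial $\uG$-bundle at $\infty$ by $\exp(\tilde hx/t)$ gives a bundle $\cE_{h,x}$. A trivialization of it is an element $u\in\uG(B_e)$ such that
\[
g:=u\exp(\tilde hx/t)\in\uG(\BdR).
\]
Given $u$, put $x'=\Ad(u)x=\Ad(g)x$ and $v'=\theta(g)v$. The two expressions show that $x'$ has no pole, and $(h,v',x')\in S(C)$. Changing $\tilde h$ multiplies $g$ on the right by some $\exp(cx)$, $c\in\BdR$, and so does not affect $v'$.

The construction makes sense in families. Let $\cM$ be the space of quadruples $(h,v,x,u)$, and define $a,b\colon\cM\to S$ by $a=(h,v,x)$ and $b=(h,v',x')$. The trivial bundles form an open substack of $\mathrm{Bun}_{\uG}$, isomorphic to the classifying stack of $G$ \cite[Theorem III.2.4]{FS}. So $a$ is a $G$-torsor over an open subspace of $S$, which is stable under specialization. The same holds for $b$, by the involution $(h,v,x,u)\mapsto(-h,v',x',u^{-1})$. In particular $a,b\colon|\cM|\to|S|$ are continuous and open, and each maps a fiber of the other onto a $G$-orbit.

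\begin{lem}\label{lem:trivial}
If $x$ is defined over $C_0\subset C$ and $h\notin C_0$, then $\cE_{h,x}$ is trivial.
\end{lem}
\begin{proof}
Suppose not. The bundle comes from the simply connected cover of the derived group, for which every semistable bundle is trivial \cite[Chapter III]{FS}. So it is not semistable. Taking an exterior power $W$ of $\g$, we get an associated vector bundle $\cE$ whose first Harder--Narasimhan step is a line bundle $\ell$ of positive degree.

Choose $\tilde h=z\in B^{\varphi=p}$. The lattice of $\cE$ at $\infty$ is $\Xi=\exp(zx/t)(W\otimes\BdR)$. Let $\omega\colon\cO(-m)\to W\otimes\cO$ be the subbundle that agrees with $\ell$ away from $\infty$, and let $k$ be maximal with $\omega\in t^k\Xi$. Then $m\ge0$ and $\deg\ell=k-m$. The condition $\omega\in t^k\Xi$ is a system of equations in $(\omega,z)$ over $C_0$. Its tangent bundle $T$ is given by
\[
\dot\omega-\dot z\,x\omega/t\in t^k\Xi .
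\]
By Lemma~\ref{lem:rigid} we have $T^+\neq0$.

Since $x\Xi\subset\Xi$, the class of $\dot\omega$ modulo $\ell$ lies in a bundle containing $\mathcal Hom(\ell,\cE/\ell)$ with colength at most $1$. Non-zero subsheaves of $\mathcal Hom(\ell,\cE/\ell)$ have degree at most $-1$, so the larger bundle has no positive slope. Thus on $T^+$ we have $\dot\omega\in\cO\omega$, and hence $\dot\omega=0$. So $T^+$ is the summand $\cO(1)$ of $\dot z$, which means that $x\omega/t\in t^k\Xi$. Therefore $x/t$ defines a map $\ell\to\cE$. It has to preserve $\ell$, and it is nilpotent, so $x\omega=0$. But then $k=0$ and $\deg\ell\le0$, a contradiction.
\end{proof}

\subsection{Contraction}
\begin{prop}\label{prop:contract}
There is a constant $c$ with the following property. Let $(h,v,x,u)\in\cM(C)$. Suppose that $(v,x)$ is defined over $C_0\subset C$ and that $h$ induces the Gauss norm of radius $r\in p^\Q$ on $C_0[h]$. Then some $G$-conjugate of $x'$ has norm at most $c/r$.
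\end{prop}
\begin{proof}
All constants below depend only on $\uG$ and the norm on $\g$. We first show that there are $c_1\ge1$ and a conjugate $x''$ of $x'$ with
\begin{equation}\label{eq:small}
\|x''\|\le c_1\|x'\|,\qquad|\theta x''|\le c_1/r .
\end{equation}
We may assume $x'\ne0$. Let $\cH$ be the completion of $C_0(h)$ and $\Gamma$ its absolute Galois group. We may take for $C$ the completed algebraic closure of $\cH$. Then $\sigma u=\mu(\sigma)^{-1}u$ for a continuous homomorphism $\mu\colon\Gamma\to G$, and $\sigma x'=\mu(\sigma)^{-1}x'$.

For real $m$, consider the points $y$ of the reduced building such that $\|\langle x',Y\rangle\|\le1$ for all $Y$ in the Moy--Prasad lattice $\g_{y,m+}$. They form a closed convex set, which is non-empty for some $m$ with $p^m$ comparable to $\|x'\|$. It is stable under the compact group $\mu(\Gamma)$, because $\Gamma$ preserves the Gauss norm. So it contains a fixed point. Move this point into a fixed chamber by changing $u$ by an element of $G$, and let $x''$ be the new value of $x'$. The first inequality in \eqref{eq:small} now holds, and $\mu(\Gamma)$ preserves a lattice $\Lambda\subset\g$ from a fixed finite list.

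We use two facts about the completion $\cH'$ of $C(s)$ for a Gauss norm with radius in $p^\Q$.
\begin{enumerate}
\item Let $\chi$ be the $\Z_p$-valued Kummer character of $s$. There is an absolute constant $k$ such that, for any Galois lattice over $\cH'$ that is trivial modulo $p^k$, the Sen operator with respect to $\chi$ is bounded by an absolute constant. This is Tate--Sen descent \cite[\S3.2]{BC} for the tower $\cH'(s^{1/p^\infty})$, whose completion is perfectoid.
\item A finite \'etale cover of a disc over $C$ splits over the concentric disc that is smaller by a factor depending only on $p$ and the degree \cite[Theorem 2.1]{Lut}.
\end{enumerate}
The extension of $\cH$ cut out by $\Lambda/p^k$ has bounded degree. The substitution $h\mapsto h+s$ maps $\cH$ to the functions on the disc $|s|<r$ over $C$. By (2) there is a constant $\kappa\in p^{\Q}$, $\kappa<1$, such that our extension splits over the field $\cH'$ of radius $\kappa r$. We transport our point along the isometric embedding $\cH\to\cH'$, so that (1) applies to $\Lambda$.

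Lift $h+s$ to $\tilde h+[s^\flat]$. An element $\sigma$ of the Galois group of $\cH'$ changes this lift by $t\chi(\sigma)s$ modulo $t^2$. Therefore
\[
\mu(\sigma)\,\sigma(\theta g)=\theta(g)\exp(\chi(\sigma)s\,\theta x).
\]
So the vectors $\Ad(\theta g)Y$, $Y\in\g$, are fixed by $\ker\chi$ and span a Galois-stable $\cH'$-space. Reading off the action, the Sen operator is $s\ad(\theta x'')$. Since $\theta x''$ lies in the derived algebra, (1) gives the second inequality in \eqref{eq:small}.

Next, there is $\eta>0$ such that any nilpotent $y\in\mathbb X(C)$ with $|\theta y|\le\eta\|y\|$ has a conjugate of norm at most $\|y\|/2c_1$. To see this, scale so that $\|y\|\in[1,p]$. By the fundamental exact sequence, $y=y_0t+y_1$ with $y_0\in\g$ and $\|y_1\|=O(\eta)$, uniformly in $C$. The invariant polynomials of $y_0$ are then $O(\eta)$. By compactness, as $\eta\to0$ the element $y$ approaches a compact set of points $et$ with $e\in\g$ nilpotent. Each such $e$ has arbitrarily small $G$-conjugates, by Jacobson--Morozov. Finitely many elements of $G$ therefore suffice.

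If all conjugates of $x'$ had norm greater than $c_1/\eta r$, we could combine this with \eqref{eq:small} to halve the norm indefinitely, which is absurd.
\end{proof}

\section{Finite length}

After enlarging $E$, the module $M^{\an}$ has a finite $G$-stable filtration whose graded pieces have infinitesimal characters. In this section $N$ denotes a $G$-equivariant coadmissible subquotient of $M^{\an}$ that has an infinitesimal character. Only finitely many characters occur.

\begin{prop}\label{prop:level}
For all large $n$ and all $N$, the module $N_{\cL_0,n}$ has finite length.
\end{prop}

\begin{prop}\label{prop:depth}
For all large $n$ and all $N\neq0$, we have $N_{\cL_0,n}\ne0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n$ for which both propositions hold. By exactness, the length of each graded piece $N$ is at most the length of $N_{\cL_0,n}$.
\end{proof}

\subsection{Supports}
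A \emph{box} consists of a finite extension of $E$ (again denoted by $E$), lattices $\cL\subset\g_E$ and $\cW\subset(E\oplus V)^*$, and a $\Z_p$-lattice $L'\subset\g$ containing $p^2L$. Its ring of functions is
\[
R=\cO_E\langle\cW\oplus\cL\rangle\otimes_{\cO_E[p^2L]}\cO_E[L'],
\]
where $e^Y\mapsto\exp Y$ for $Y\in p^2L$. A point $(h,v,x)$ \emph{lies in the box} if $\cW$ and $\cL$ are integral at it and $e^Y=\exp Y$ there for $Y\in p^2L$. This does not depend on $L'$. Every point lies in the interior of some box.

For $n\gg0$ let $A_n$ be the crossed product, over $H_n$, of the completion of $U(\cW\rtimes p^n\cL)$ with the group $\exp(p^nL')$. Given $j$, for $n\gg0$ we have an isomorphism
\begin{equation}\label{eq:quant}
R/p^j\cong A_n/p^j,\qquad Y\mapsto p^nY,\quad e^Y\mapsto\exp(p^nY),
\end{equation}
since all commutators and Campbell--Hausdorff corrections are $O(p^n)$. Here and below, the meaning of $n\gg0$ does not depend on $N$.

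Let $\cN$ be the largest quotient of the $A_n[1/p]$-module $E\langle\cW\rangle\widehat\otimes N_{\cL,n}$ that is killed by the ideal of $V^+$ and by all polynomial maps $\sum f_iY_i\colon V\to\g_E$ that take $v$ into $\fn_v$ for $0\ne v\in V^+$. Choose a finitely generated $A_n$-lattice $\cN^\circ\subset\cN$.

A \emph{model} is the formal blow-up $\fZ$ of $\operatorname{Spf}R$ along an open ideal $\fa$. Let $\fa_n\subset A_n$ be the two-sided ideal corresponding to $\fa$ under \eqref{eq:quant}, and put $\widetilde\cN=\bigoplus_l\fa_n^l\cN^\circ$. The Rees algebra $\bigoplus\fa^l$ is finitely presented over $R$, and $\fa$ contains a power of $p$. Hence, given $j$, for $n\gg0$ its relations (including commutativity) hold in $\bigoplus\fa_n^l/p^j\fa_n^l$. So $\widetilde\cN/p^j$ defines a coherent sheaf on $\fZ$ that is flat over $\cO_E/p^j$. Let $Z_n(\fZ)$ be its support.

\begin{lem}\label{lem:compat}
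Each of the following holds for $n\gg0$.
\begin{enumerate}
\item $Z_n(\fZ)$ is independent of $\cN^\circ$, and $Z_n(\gamma\fZ)=\gamma Z_n(\fZ)$ for $\gamma\in G$.
\item If $\fZ'\to\fZ$ is obtained by enlarging $E$ or $L'$, or by replacing $\fa$ with $\fa\fa'$, then $Z_n(\fZ')$ maps onto $Z_n(\fZ)$.
\item Let $R_1$ be the ring of a box with $\cL_1\supset\cL$, $\cW_1\supset\cW$ and the same $L'$. Then $\operatorname{Spf}R_1$ is a chart of the blow-up of an open ideal $\fc\subset R$. Over this chart, the support for $\fc\fa$ is the support for $\fa R_1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Different lattices give commensurable Rees modules. So the same homogeneous elements act nilpotently on their reductions. The second claim is transport of structure.

(2) Enlarging $E$ is a base change. When enlarging $L'$ we can use the same lattice, and then the Rees module does not change. For $\fa\fa'$, use the bigraded module $\bigoplus\fa_n^l\fa_n'^m\cN^\circ$. It shows that the image of $Z_n(\fZ')$ is the support on $\fZ$ attached to the lattice $\fa_n'^m\cN^\circ$ for large $m$. Now apply (1).

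(3) For a large $c$, let $\fc$ be generated by $p^c$, $p^c\cL_1$, $p^c\cW_1$ and the $p^{c-2}(e^Y-1)$ with $Y\in p^2L_1$. The chart where $p^c$ generates $\fc$ is $\operatorname{Spf}R_1$. On it the Rees module becomes $\bigoplus\fa_n^l\Lambda$, with $\Lambda=\bigcup_m(p^{-c}\fc_n)^m\cN^\circ$. The $p$-adic completion of $\Lambda$ is a module over the algebra $A_{1,n}$ of the new box. After inverting $p$ it is the universal Banach $A_{1,n}[1/p]$-module receiving a map from $\cN$. So it is a lattice in the module $\cN_1$ of that box.
\end{proof}

Let $S_\fZ$ be the set of reductions of the adic points of the box whose rank one generization lies in $|S|$. It is closed in the special fiber, since the reduction map is closed. By Proposition~\ref{prop:dim}, $\dim S_\fZ\le d$.

\begin{lem}\label{lem:supp}
We have $Z_n(\fZ)\subset S_\fZ$ for $n\gg0$.
\end{lem}
\begin{proof}
Let $w=(h,v,x)$ be a rank one point of the box outside $S$. We claim that, after enlarging $E$ and $L'$, there are $\phi\in R$ and $0\ne c\in\cO_E$ such that $|c|<|\phi(w)|$ and $\phi$ kills $\cN^\circ/c$, for $n\gg0$ and a suitable $\cN^\circ$. If $x$ is nilpotent, a multiple of one of the equations defining $\cN$ will do.

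Otherwise, take $H$ in subsection~\ref{sec:nilp} to stabilize $\cL$ and to satisfy $\log H\subset p^2L$. Proposition~\ref{prop:nilp} gives $\phi\in\Z_p[\g]$ and $c$ with $\|\phi\|_\Pi<|c|<|\phi(x)|$. Each $b_i^{p^n}$ is divisible by $p$ in the crossed product of $U_{\cL,n}$ with $H$. So the map $M\to M^{\an}_{\cL,n}$ is bounded for $\|\cdot\|_{\rho_n}$, and the image of the unit ball generates a lattice under $U_{\cL,n}$ and $\exp(p^nL')$. For $n\gg0$, $\phi_n$ is divisible by $c$ on the unit ball and is central modulo $c$. So it is divisible by $c$ on this lattice, and likewise on the induced lattices in $N_{\cL,n}$ and $\cN$. This proves the claim.

For such a pair, the support on the blow-up of $(\phi,c)$ lies in the chart $|\phi|\le|c|$. The adic points that reduce outside $S_\fZ$ form a quasi-compact set. By the claim it is covered by finitely many sets $|\phi|\ge|c'|$ with $|c'|>|c|$. Pass to a model dominating $\fZ$ and these finitely many blow-ups, and apply Lemma~\ref{lem:compat}(2).
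\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Fix a lattice $V^\circ\subset V$ stable under the Chevalley group. For $r\in p^\Q$, the \emph{standard box of radius $r$} is given by $\cL_0$, $L'=p^2L_0$, $v\in V^\circ$ and $|h|\le r$. Its special fiber is an affine space.

The $\mathbb G_m$-torsor of primitive highest weight vectors over the flag scheme maps quasi-finitely to $V^\circ$. Pull back $\Loc_n(N)$ to the product of this torsor with the disc $|h|\le r$. Its sections over an affine open form an $A_n[1/p]$-module that is killed by the equations defining $\cN$. So they receive a map from $\cN$, whose image generates them over the functions. Hence an element of $R$ that is nilpotent on $\cN^\circ/\varpi$ is nilpotent on their reduction. This shows that
\begin{equation}\label{eq:product}
Z_n(\operatorname{Spf}R)\supset\mathbb A^1\times Z'_n,\qquad\dim Z'_n=\dim\Ch_n(N)+1,
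\end{equation}
for a closed set $Z'_n$ that is independent of $r$. By Lemma~\ref{lem:supp} we get $\dim\Ch_n(N)\le\delta$, and Lemma~\ref{lem:loc} applies.
\end{proof}

\subsection{Continuation argument}\label{sec:cont}
Suppose given subquotients $N=N^{(n)}$ for an infinite set of integers $n$, and form $Z_n$ using $N^{(n)}$. Fix a non-principal ultrafilter on this set; ``almost all'' refers to it. Let $\Sigma$ be the set of $w\in|S|$ of residual transcendence degree $d$ with the following property: for every box containing $w$ and every model $\fZ$ of it, the reduction of $w$ lies in $Z_n(\fZ)$ for almost all $n$. By Lemma~\ref{lem:compat}, $\Sigma$ is $G$-stable, and it suffices to test one pair $(\cL,\cW)$.

\begin{lem}\label{lem:lift}
Let $\eta\in S_\fZ$ be a point whose closure has dimension $d$. If $\eta\in Z_n(\fZ)$ for almost all $n$, then $\eta$ is the reduction of a point of $\Sigma$.
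\end{lem}
\begin{proof}
For $\fZ'\to\fZ$ as in Lemma~\ref{lem:compat}(2), the points of $S_{\fZ'}$ above $\eta$ are generic points, so they are finite in number. Those lying in $Z_n(\fZ')$ for almost all $n$ form an inverse system of non-empty finite sets. An element of the limit is an adic point whose rank one generization lies in $|S|$. It has residual transcendence degree $d$, so it has rank one by Proposition~\ref{prop:dim}.
\end{proof}

By a \emph{function} near a point of $|S|$ we mean a quotient of elements of the ring of a box, with denominator non-zero at the point. On $|\cM|$ we use pullbacks of functions by $a$ and $b$. A bar denotes reduction.

\begin{lem}\label{lem:persist}
Let $f,f'$ be finite tuples of functions that are integral at a point. Suppose that $\bar f$ is algebraically independent over $\overline\F_p$ there, and that $\bar f'$ is algebraic over $\overline\F_p(\bar f)$. Consider a sufficiently close point at which $f$ is still integral with independent reductions. Then $f'$ is integral there, and $(\bar f,\bar f')$ has the same ideal of relations.
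\end{lem}
\begin{proof}
Choose generators of the ideal of relations, including a non-zero relation between $\bar f$ and each $\bar f'_j$. Lift them to polynomials $Q$ with the same monomials. The conditions $|Q(f,f')|<1$ are open. At the new point the leading coefficient in $f'_j$ is a unit, so $f'_j$ is integral. The new ideal of relations is prime, contains the old one, and has no smaller dimension.
\end{proof}

For $f=(f_1,\dots,f_{d-1})$, we say that $(h,f)$ is \emph{generic of radius $r$} at a point if $|\sum c_{m,\alpha}h^mf^\alpha|=\max|c_{m,\alpha}|r^m$ there, for all polynomials over $\Cp$.

\begin{prop}\label{prop:cont}
Suppose that $(h,f)$ is generic of radius $r_0>0$ at $w_0\in|S|$. Let $\Omega_r$ be the set of points of $|S|$ where it is generic of radius $r$. Then $w_0$ has arbitrarily small neighborhoods $U$ such that the condition $\Sigma\cap U\cap\Omega_r\ne\varnothing$ is independent of $r\in p^\Q$ close to $r_0$.
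\end{prop}
\begin{proof}
Take a box with $w_0$ in its interior. Let $U$ be defined in it by finitely many inequalities $|\phi_j|\le|c_j|$ or $|\phi_j|\ge|c_j|$, with $\phi_j\in R$ and $c_j\neq0$, that are strict at $w_0$. We arrange that $f$ is regular on $U$ and that $\cW\oplus\cL$ has absolute value less than $1$ there.

On the compact set $U\cap\Omega_{r_0}$, each $|\phi_j|$ is locally constant where it is non-zero. Indeed, by Proposition~\ref{prop:dim}, at such a point some $c\phi_j^eh^m$ with $e\geq 1$ is a unit. Its reduction is algebraic over that of $f$, together with that of a rescaling of $h$ if $r_0\in p^\Q$. So Lemma~\ref{lem:persist} applies. After shrinking $U$ slightly, we may thus assume that all the inequalities are strict on $U\cap\Omega_{r_0}$.

Let $r_1<r_2$ in $p^\Q$ be close to $r_0$, with one of them equal to $r_0$ if $r_0\in p^\Q$. It suffices to compare the conditions for $r_1$ and $r_2$. After enlarging $E$, Raynaud's theory gives a model $\fZ$ and an open $\mathfrak U\subset\fZ$ with generic fiber $U\cap\{|f_i|=1,\ r_1\le|h|\le r_2\}$, together with a morphism
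\[
\pi\colon\mathfrak U\to\operatorname{Spf}\cO_E\langle y,y',f_1^{\pm1},\dots,f_{d-1}^{\pm1}\rangle/(yy'-c).
\]
Here $y$ and $y'$ are multiples of $h$ and $h^{-1}$, and $|c|=r_1/r_2$. Let $\eta_1,\eta_2$ be the generic points of the special fiber of the target, corresponding to $r_1,r_2$. Let $\zeta$ be the generic point of $y=y'=0$.

We claim that $S_\fZ\cap\mathfrak U$ is proper over the local scheme $\{\zeta,\eta_1,\eta_2\}$. Let $Q=\sum q_m(f)h^m$ be a non-zero polynomial. Once $r_1,r_2$ are close to $r_0$, a single term dominates in the Gauss norm for all radii in $(r_1,r_2)$. Then $|Q|=\|q_m\||h|^m$ at every point reducing into the local scheme. So as $r_1,r_2\to r_0$, the rank one generizations of these points in $U\cap|S|$ accumulate only on $\Omega_{r_0}$. By compactness we may assume that they satisfy the strict inequalities.

Now the generic fiber of $\mathfrak U$ is closed in a relative unit polydisc. Its coordinates are the $\phi_j/c_j$ or $c_j/\phi_j$, a basis of $\cW\oplus\cL$, and the $e^Y-1$ for $Y$ in a basis of $L'$. We may choose $\fZ$ so that this embedding extends to a proper morphism on $\mathfrak U$. It sends our set into the zero section, which proves the claim.

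Let $\cF$ be the sheaf on $\mathfrak U$ given by $\widetilde\cN/c$, for $n\gg0$. Since it lifts to a flat sheaf modulo $c^2$ and $yy'=c$, the periodic complex
\begin{equation}\label{eq:periodic}
\cdots\to\cF\xrightarrow{y}\cF\xrightarrow{y'}\cF\to\cdots
\end{equation}
is exact. By the claim and Lemma~\ref{lem:supp}, the $(R^i\pi_*\cF)_\zeta$ are finitely generated over $\cO_\zeta/c$. For any such module $P$, consider the Herbrand difference
\[
e(P)=\operatorname{length}(P[y]/y'P)-\operatorname{length}(P[y']/yP).
\]
It is additive. Up to sign it equals $\operatorname{length}P_{\eta_1}-\operatorname{length}P_{\eta_2}$, as one checks on modules killed by $\varpi$ and by one of $y,y'$. Moreover, $\sum(-1)^ie((R^i\pi_*\cF)_\zeta)$ is the difference of the Euler characteristics over $\zeta$ of the two cohomology sheaves of \eqref{eq:periodic}. Indeed, both expressions are additive in $\cF$, and they agree on sheaves killed by $y$ or by $y'$. So this sum is zero.

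Since $\dim S_\fZ\le d$, the support of $\cF$ is finite over $\eta_1$ and $\eta_2$, and the higher direct images vanish there. Hence $\pi_*\cF$ has the same length at $\eta_1$ and $\eta_2$. In particular $Z_n(\fZ)$ meets $\pi^{-1}(\eta_1)$ if and only if it meets $\pi^{-1}(\eta_2)$. By Lemma~\ref{lem:lift}, it meets $\pi^{-1}(\eta_i)$ for almost all $n$ exactly when $\Sigma\cap U\cap\Omega_{r_i}\neq\varnothing$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:depth}}
Suppose that the proposition fails. Then for infinitely many $n$ there is a subquotient $N=N^{(n)}$ with
\[
N_{\cL_0,n}\ne0,\qquad N_{p^{-1}\cL_0,n}=N_{\cL_0,n-1}=0 .
\]
Form $\Sigma$ as in subsection~\ref{sec:cont}. It meets no box with lattice $p^{-1}\cL_0$, and it is $G$-stable. So there is $\epsilon>0$ such that
\begin{equation}\label{eq:away}
\|\gamma x\|>\epsilon\qquad\text{for all }(h,v,x)\in\Sigma,\ \gamma\in G.
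\end{equation}

By Lemmas~\ref{lem:loc} and~\ref{lem:supp}, the sets $Z'_n$ in \eqref{eq:product} have dimension $d-1$, and there are only finitely many possibilities for their components of that dimension. So one irreducible $Z'$ of dimension $d-1$ lies in $Z'_n$ for almost all $n$. Among the coordinates $(v,\theta x)$ of the standard box, choose $f^0=(f^0_1,\dots,f^0_{d-1})$ algebraically independent on $Z'$.

For real $r>0$, let $\Phi_r\subset|S|$ be the set of points at which $(v,x)$ satisfies the conditions of the standard box and $(h,f^0)$ is generic of radius $r$. The union of the $\Phi_r$ over a compact interval is compact. By Lemma~\ref{lem:lift}, $\Sigma\cap\Phi_r\ne\varnothing$ for all $r\in p^\Q$.

At a point of $\Phi_r$, let $C_0$ be the field generated by $(v,x)$. By Proposition~\ref{prop:dim}, it has value group $p^\Q$ and its residue field is algebraic over $\overline\F_p(\bar f^0)$. So $h$ induces the Gauss norm of radius $r$ over $C_0$. Lemma~\ref{lem:trivial} then gives $\Phi_r\subset a(|\cM|)$. Put
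\[
I=\{r\in p^\Q\mid\text{there is }\tau\in|\cM|\text{ with }a(\tau)\in\Phi_r,\ b(\tau)\in\Sigma\}.
\]
By Proposition~\ref{prop:contract} and \eqref{eq:away}, $I$ is bounded above. We obtain a contradiction by showing that its closure in $\mathbb R_{>0}$ is non-empty and open.

\emph{The set $I$ is non-empty.} Consider the coordinates $(v,\theta x)$ of the standard box, and the $p^{-2}e^Y$ for $Y$ in a basis of $p^2L_0$. Let $\cM_1\subset|\cM|$ be the open set where the pullbacks of each of these by $a$ and $b$ differ by less than $1$. It contains all $(0,v,x,1)$. So the open set $b(\cM_1)$ contains the locus $h=0$, and by compactness it contains $\Phi_r$ for small $r$. If $\tau\in\cM_1$ and $b(\tau)\in\Sigma\cap\Phi_r$, then $a(\tau)\in\Phi_r$. Hence all small $r\in p^\Q$ lie in $I$.

\emph{The closure of $I$ is open.} Let $r_i\in I$ tend to $r_0>0$, and choose $\tau_i$ accordingly. The points $a(\tau_i)$ have an accumulation point in $\Phi_{r_0}$. Write it as $a(\tau_0)$ and put $w_0=b(\tau_0)$. Realize $\tau_0=(h,v,x,u)$ over the completed algebraic closure of $\cH(w_0)$, and let $C_0$ be generated by $(v,x)$.

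The Galois group of $\cH(w_0)$ moves $(v,x)$ within its $G$-orbit, so it preserves $C_0$. Therefore the minimal polynomials of the $\bar f^0_j$ over the residue field of $\cH(w_0)$ have their coefficients in the residue field of $C_0$. Choose a transcendence basis among these coefficients and lift it to functions $f=(f_1,\dots,f_{d-1})$ near $w_0$. At $\tau_0$, the reductions of $b^*f$ and of $a^*f^0$ are two transcendence bases of the residue field of $C_0$.

Apply Lemma~\ref{lem:persist} to these two bases in both directions, and to the coordinates of the standard box and the $p^{-2}(e^Y-1)$. We get an open neighborhood $\cM_0$ of $\tau_0$ such that
\begin{equation}\label{eq:match}
a(\tau)\in\Phi_r\iff b(\tau)\in\Omega_r\qquad(\tau\in\cM_0,\ r>0),
\end{equation}
where $\Omega_r$ is defined using $f$. Choose $U\subset b(\cM_0)$ as in Proposition~\ref{prop:cont}. Since $a$ is open, there are $r_i$ arbitrarily close to $r_0$ for which $a(\tau_i)=a(\tau_i')$ with $\tau'_i\in\cM_0\cap b^{-1}(U)$. The point $b(\tau'_i)$ is $G$-conjugate to $b(\tau_i)$, so it lies in $\Sigma\cap U\cap\Omega_{r_i}$. By Proposition~\ref{prop:cont}, $\Sigma\cap U\cap\Omega_r\neq\varnothing$ for all $r\in p^\Q$ close to $r_0$. Lifting such a point to $\cM_0$ and using \eqref{eq:match}, we find that $r\in I$. This completes the proof.\qed

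\end{document}
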